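# Brownian control problems approximate general processing networks, with a sharp rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the optimal cost of a stochastic processing network in heavy traffic with the value of its Brownian control problem. When queue lengths are scaled by $r$, the two differ by $O(r^{-1/2}\log^8 r)$, and the exponent $1/2$ cannot be improved. Activities may use several resources and buffers at once, the workload may have any dimension, and the static plan need not be unique. Buffers may be finite or infinite, and the cost may be discounted or long-run average. The proof converts any near-optimal Brownian control into a network policy.

## 1. Introduction

Harrison [10] proposed to control a heavily loaded network by solving a Brownian control problem (BCP) and translating the solution back. To justify this, one must show that no policy beats the BCP value and that some policy attains it. Atar and Shifrin [5] did both for one server with finite buffers. To my knowledge, the best results for networks are the following.

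- For one-dimensional workload and a unique static plan, asymptotically optimal policies are known [2, 6]. In one discrete-time model the error is logarithmic [14].
- For higher-dimensional workload, Budhiraja and Ghosh [8] proved convergence of discounted values, without a rate. Each activity must use one server and one buffer, and buffers are infinite. They also assume a unique static plan, nondegenerate noise and a Lipschitz Skorokhod map.
- For average cost in resource sharing networks, Budhiraja, Conroy and Johnson [7] proved the lower bound. The policies of [9] attain the "hierarchical greedy ideal", which need not be optimal.
- For a non-unique static plan, Atar, Castiel and Reiman proved the lower bound for parallel servers with one-dimensional workload [3]. They attained it for two classes and two servers [4].

Recently Ata, Guang, Harrison and Si [1] proposed a general translation method, whose near optimality is a conjecture.

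Theorem 1 gives matching bounds, with a rate, for a class containing all these network structures. In particular, for light-tailed primitives, it attains the bound of [3] for any number of classes and servers. It also identifies the heavy-traffic optimal average cost of multiclass networks, resource sharing networks and continuous-time input-queued switches.

The proof needs no regularity of the value function or of a free boundary. Instead, each system simulates the other. We couple each activity's noise to a Brownian motion in independent blocks, and give the simulating system a small head start so that it never needs the future. I borrow safety stocks and discrete review (see [2, 8]), time stretching [13], and the use of strong approximation in optimization problems [12].

## 2. Model and theorem

### The network

There are $J$ independent activities. Activity $j$ performs i.i.d. *operations* $(\tau,\phi)$: after receiving effort $\tau>0$, an operation changes the buffer contents by $\phi\in\mathbb R^m$. We assume that $\phi$ is bounded and that
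$$P(\tau>s+u)\le Ce^{-u/C}P(\tau>s),\qquad s,u\ge0.\tag{1}$$
This covers phase-type, gamma and bounded durations. For activity $j$ put
$$\bar\tau_j=E\tau,\qquad R_j=E\phi/\bar\tau_j,\qquad \Sigma_j=\operatorname{Cov}(\phi-R_j\tau)/\bar\tau_j .$$
Let $R$ have columns $R_j$. Let $F_j(u)$ be the sum of the $\phi$'s completed with effort $u$.

Allocations lie in $\mathcal A=\{a\ge0:Aa=\mathbf 1\}$, where $A\ge0$ has no zero column. Idling a resource is an activity with $\phi=0$. An arrival stream is an activity with a private resource, and admission control means that this resource may idle.

Fix $\beta\in\mathbb R^J$ and put $b(p)=\sum_j\beta_jp_jR_j$. In network $r\in\mathbb N$, with cumulative allocation $T(t)=\int_0^ta(s)\,ds$, the scaled state is
$$X(t)=x+\frac1r\sum_jF_j\big((r^2+\beta_jr)T_j(t)\big)=x+rRT(t)+b(T(t))+N(t).\tag{2}$$
Here $N(t)=\sum_jN_j(T_j(t))$ and $N_j(s)=r^{-1}F_j((r^2+\beta_jr)s)-(r+\beta_j)R_js$.

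A policy is non-anticipating: it uses only past completions and an independent random seed. At any stopping time, given the history, future operations have their original laws and those in progress have their laws conditioned on age, all independently.

The state must stay in a set $S$ with nonempty interior. It is either a polytope (the *bounded case*) or a pointed polyhedral cone such as $\mathbb R_+^m$ (the *cone case*). Every allocation is allowed at distance at least $C/r$ from $\partial S$. Closer to the boundary the model may impose any rules that keep $X$ in $S$ and always permit some allocation.

Let $h\ge0$ be convex and piecewise linear, with $h(x)\ge|x|/C-C$ on $S$. Let $c\in\mathbb R_+^J$ give activity costs, such as rejection penalties. The cumulative cost is
$$\Gamma(t)=\int_0^th(X)\,ds+r\,c\cdot T(t).$$
We call the last term the *control cost*. The criterion is either
$$\mathcal J(\Gamma)=E\int_0^\infty\alpha e^{-\alpha t}\Gamma(t)\,dt\quad\text{(discounted)},\qquad\text{or}\qquad \mathcal J(\Gamma)=E\limsup_{t\to\infty}\frac{\Gamma(t)}t\quad\text{(average)}.$$
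Let $V^r(x)$ be its infimum over policies.

### The Brownian problem

Let $\mathcal P$ be the cone generated by $\mathcal A$. Define the duration $\|p\|$ of $p\in\mathcal P$ by $Ap=\|p\|\mathbf 1$. It is additive and comparable to $|p|$. Put
$$\mathcal A_0=\{a\in\mathcal A:Ra=0,\ c\cdot a=0\},\quad \mathcal C=R\mathcal P,\quad \mathcal C_0=\{Rp:p\in\mathcal P,\ c\cdot p=0\},\quad \mathcal L=\mathcal C_0\cap(-\mathcal C_0).$$
The elements of $\mathcal A_0$ are the static plans, or *modes*, and $\mathcal L$ is the space of free reversible displacements. The workload map $\Pi$ is the orthogonal projection onto $\mathcal L^\perp$. Put $\sigma(a)=(\sum_ja_j\Pi\Sigma_j\Pi)^{1/2}$.

A *Brownian control* from $z$ consists of the following adapted processes on some filtered probability space:

- a progressive $a(t)\in\mathcal A_0$, with $\bar T(t)=\int_0^ta\,ds$;
- a continuous martingale $M$, with $M(0)=0$ and $\langle M\rangle_t=\int_0^t\sigma(a)^2ds$;
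- a càdlàg $U$ with $U(0-)=0$ and increments in $\mathcal P$;
- a càdlàg $Z$ with values in $S$, satisfying
$$\Pi Z=\Pi\big(z+b(\bar T)+RU\big)+M.\tag{3}$$

Its cumulative cost is $\Gamma^B(t)=\int_0^th(Z)\,ds+c\cdot U(t)$. Let $V(z)=\inf\mathcal J(\Gamma^B)$. With one mode, this is Harrison's BCP in workload form [11]. In the setting of [3], it is the workload control problem studied there.

### Assumptions

**(A1) Heavy traffic.** $\mathcal A_0\ne\emptyset$. In the cone case $S\cap(-\mathcal C_0)=\{0\}$, so no backlog can be cleared for free at fluid speed.

**(A2) Controllability.** In the bounded case $\mathcal C=\mathbb R^m$. In the cone case $\mathcal C\cap S$ has nonempty interior.

**(A3) No deadlock.** For large $r$ and $r^{-1/2}\le u\le1/C$, after any history, some policy brings $X$ to distance at least $u$ from $\partial S$ within time $Cu/r$, with conditional probability at least $1/2$.

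**(A4) Constant rank.** $\sigma(a)$ has the same rank for all modes. This is automatic for a unique mode or for nondegenerate noise.

**(A5) Subcriticality.** For average cost in the cone case, called *Case E* below, $c=0$ and $-b(a)\in\operatorname{int}\mathcal C$ for some mode $a$.

Section 6 checks these conditions for the standard models.

**Theorem 1.** *Assume (A1)–(A5). For either criterion, uniformly over $x$ in bounded subsets of $S$, and for all large $r$,*
$$|V^r(x)-V(x)|\le Cr^{-1/2}\log^8r .$$
*From any Brownian control of cost at most $V(x)+\varepsilon$, with $\varepsilon\le1$, Section 5 constructs a policy of cost at most $V(x)+\varepsilon+Cr^{-1/2}\log^8r$. There is a discounted example with $V^r(0)-V(0)\ge r^{-1/2}/C$.*

For instance, at load $1-1/r$ with linear holding costs, the unscaled optimal average cost is $rV+O(r^{1/2}\log^8r)$.

The tail condition (1) is stronger than the moment conditions of [3, 8]. Mixtures of finite and infinite buffers are not covered. Our policy is randomized and preemptive, and it is not the policy proposed in [1].

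## 3. Tools

Throughout, $r$ is large and
$$\delta=1/r,\qquad g=\log r,\qquad \eta=\delta^{1/2}g^7,\qquad \lambda=\eta g .$$
Constants $C,K$ never depend on $r$ or on the control.

Given a filtration $(\mathcal G_k)$, call $\mathcal G_{k+1}$-measurable variables $\xi_k$ *tame* if $E[|\xi_k|^p\mid\mathcal G_k]\le C_p$ for all $p$ and $k$. The martingale strong law applies to tame variables and their powers.

Fix $x^\circ$ and $\rho>0$ such that the ball $B(x^\circ,\rho)$ lies in $S$. Fix $a^\circ$ in the relative interior of $\mathcal A_0$, satisfying (A5) in Case E. In the cone case, choose a basis $v_1,\dots,v_m$ in $\mathcal C\cap S$ and put $v=\sum v_i$. In the bounded case put $v=0$. In both cases $v\in\operatorname{int}\mathcal C$ and $S+\mathbb R_+v\subset S$.

In Case E, fix $\kappa>0$ with $4\kappa|v|\le\rho$ and $-b(a^\circ)-2\kappa v\in\mathcal C$. Otherwise put $\kappa=0$.

Let $\mathsf B_\theta$ be the Brownian problem with state space $S_\theta=(1-\theta)S+\theta x^\circ$ and with $\theta\kappa tv$ added to $b(\bar T(t))$ in (3). By convexity,
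$$S_\lambda+B(0,\lambda\rho)\subset S,\qquad S+B(0,\lambda\rho)\subset S_{-\lambda}.$$

**Lemma 2 (polyhedral facts).**

(a) There is $\ell\perp\mathcal L$ such that each vertex $a$ of $\mathcal A$ either is *null* (meaning $Ra\in\mathcal L$ and $c\cdot a=0$) or satisfies $\ell\cdot Ra+Cc\cdot a\ge1$. In the cone case, also $\ell\cdot x\ge|x|$ on $S$.

(b) There is a linear map $Q:\mathcal L\to\mathbb R^J$ with $RQy=y$, $AQy=0$ and $c\cdot Qy=0$, such that $a^\circ+Qy\in\mathcal A$ for $|y|\le1/C$.

(c) Each $y\in\mathcal C$ equals $Rp$ for some $p\in\mathcal P$ with $\|p\|\le C|y|$ and $c\cdot p\le C|\Pi y|$.

(d) If $p\in\mathcal P$ and no vertex $a$ of $\mathcal A_0$ satisfies $\delta a\le p$, then $\|p\|\le C(\delta+|Rp|+c\cdot p)$.

(e) There is a $C$-Lipschitz map $\psi:\Pi S_\lambda\to S_\lambda$ such that $\psi(w)$ minimizes $h$ on $\{x\in S_\lambda:\Pi x=w\}$.

*Proof.* (a) The cone $\Pi\mathcal C_0$ is pointed, so some $\ell_1\perp\mathcal L$ is positive on $\mathcal C_0\setminus\mathcal L$. In the cone case, (A1) and separation give an $\ell_2$ that is nonnegative on $\mathcal C_0$ and positive on $S\setminus\{0\}$. Take a large multiple of $\ell_1+K\ell_2$, with $\ell_2=0$ in the bounded case.

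(b) For $y$ in a basis of $\mathcal L$, write $y=Rp$ and $-y=Rp'$ with $c\cdot p=c\cdot p'=0$. Then $p+p'$ is a multiple of a mode, so $p$ is supported on the support of $a^\circ$. Set $Qy=p-\|p\|a^\circ$.

(c) Apply Carathéodory's theorem separately to $\Pi y\in\mathcal C$ and $y-\Pi y\in\mathcal C_0$.

(d) Otherwise, after normalizing, there are counterexamples with $\delta_n\to0$ and $p_n\to p\in\mathcal A_0$. This $p$ dominates a positive multiple of a vertex of $\mathcal A_0$, and eventually $p_n\ge p/2$. This is a contradiction.

(e) The fibres are compact by (a). Take the lexicographically least minimizer. Its coordinates are the values of successive linear programs. Such a value is Lipschitz in the right-hand side, with a constant depending only on the matrix and the objective. ∎

We use Zaitsev's multidimensional Komlós–Major–Tusnády theorem [16] in the following form. A sum of $r$ i.i.d. centered vectors with an exponential moment can be coupled to a centered Gaussian vector of the same covariance so that their distance exceeds $C\log r+u$ with probability at most $Ce^{-u/C}$.

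Restart all clocks at a stopping time. Set aside the operation in progress at activity $j$, and group the later ones into *blocks* of $r$. Let $B_j$ be a Brownian motion with covariance $\Sigma_j$, and cut its increments into *segments* of duration $\delta\bar\tau_j$. Use Zaitsev's theorem to couple $\delta\sum(\phi-R_j\tau)$ over block $i$ with the total increment of segment $i$. Make these block–segment pairs independent of each other and of the past.

Let $\vartheta_j(s)$ be $\delta^2\bar\tau_j$ times the number of operations completed when $T_j=s$.

**Lemma 3 (coupling).** Fix $C_0$. Let $L\ge1$, $G=\log(rL)$ and $H\ge\delta LG^2$. With conditional probability at least $1-Ce^{-G^2/C}$,
$$|\vartheta_j(s)-s|<H,\qquad |N_j(s)-B_j(s')|\le C\sqrt H\,G^2$$
for all $j$, all $s\le C_0L$ and all $s'\ge0$ with $|s-s'|\le C_0H$.

*Proof.* Consider the first $Cr^2L$ operations. By (1), Bernstein's inequality and a union bound, the following hold with the stated probability.

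- Every duration, including the residual one, is at most $G^2$.
- Partial sums of $\tau-\bar\tau_j$ are at most $r\sqrt L\,G^2/4$ in size.
- Partial sums of $\phi-R_j\tau$ within a block are at most $\sqrt r\,G^2$ in size.
- Partial sums of the unscaled block coupling errors are at most $\sqrt{rL}\,G^2$ in size. Indeed, these errors are independent and centered, with subexponential norm $O(g)$.
- $B_j$ oscillates by at most $C\sqrt H\,G^2$ on intervals of length $CH$ in $[0,C(L+H)]$.

The first two items give the bound on $\vartheta_j$. Up to $C\delta G^2$, $N_j(s)$ equals $\delta\sum(\phi-R_j\tau)$ over completed operations. The last three items then give the second bound. ∎

"With high probability" (whp) will mean with conditional probability at least $1-C_p(rL)^{-p}$ for every $p$.

**Lemma 4.** Let $\xi_k$ be tame with $E[\xi_k\mid\mathcal G_k]\le-1/2$. Put $\Lambda_0=0$ and $\Lambda_{k+1}=(\Lambda_k+\xi_k)^+$. Then $\limsup n^{-1}\sum_{k\le n}\Lambda_k^2\le C$ almost surely.

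*Proof.* Taylor's formula gives $E[\Lambda_{k+1}^{p+1}-\Lambda_k^{p+1}\mid\mathcal G_k]\le C-\Lambda_k^p$ for $p=2,4$. The case $p=4$ gives $\sum_{k\le n}E\Lambda_k^4\le Cn$. Hence the martingale part of $\Lambda_n^3$ is $o(n)$ almost surely. Now sum the case $p=2$. ∎

**Repairing an error.** Let $D$ be adapted and càdlàg, with $D(0-)=0$. We define a control $U^D$ that compensates for $D$.

In the cone case, take $\gamma\ge0$ and reflect at zero each coordinate of $D(t)-\gamma tv$ in the basis $(v_i)$. Since $v_i\in\mathcal C\cap S$, this gives
$$Y(t)=D(t)-\gamma tv+RU^D(t)\in S,\qquad |Y(t)|\le C\sup_{0-\le s\le t}\big(C|D(t)-D(s)|-\gamma(t-s)\big).\tag{4}$$
If $\gamma=0$, then also $\|U^D(t)\|\le C\sup_{s\le t}|D(s)|$.

In the bounded case, choose a tolerance $\omega$. Use Lemma 2(c) to reset $Y=D+RU^D$ to zero whenever $|Y|\ge\omega$.

**Lemma 5 (mixing).** We have $V(x)\le C$. Further, take a control for $\mathsf B_\theta$ from $x$, with $|\theta|\le1/2$. Let $0<\mu\le1$ and $z^0\in\{x,x^\circ\}$. Then there is a control for $\mathsf B_{(1-\mu)\theta+\mu/2}$ from $(1-\mu)x+\mu z^0$ that uses the modes $a'=(1-\mu)a+\mu a^\circ$ and costs at most $C\mu$ more.

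*Proof.* The matrix $\sigma(a)^2$ is affine in $a$, so its range lies in that of $\sigma(a^\circ)^2$. By (A4) the ranges are equal. Hence $\sigma$ is Lipschitz on $\mathcal A_0$. On an enlarged space write $M=\int\sigma(a)\,dW$. Then
$$\int\sigma(a')\,dW=(1-\mu)M+\mu M^0,$$
where the martingale $M^0$ has integrand bounded by $C$.

We construct a process
$$Z^0(t)=z^0+(b(a^\circ)+\kappa v/2)t+M^0(t)+RU^0(t)\in S_{1/2}$$
of cost at most $C$. It has the form $x^\circ+Y$, with $Y$ a repaired process.

- In the bounded case use tolerance $\rho/2$. The numbers of resets in unit time intervals are tame.
- In the discounted cone case use (4) with $\gamma=0$. Here $E\|U^0(t)\|^2\le C(1+t)^2$.
- In Case E first push at the constant velocity $-b(a^\circ)-2\kappa v$, then use (4) with $\gamma=3\kappa/2$. Divide time into intervals of a large constant length $K$, and let $\xi_k=C\operatorname{osc}_k(M^0)-\gamma K$. On interval $k$ we have $|Y|\le C(1+\Lambda_{k+1})$, so Lemma 4 bounds the average cost.

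Take $(1-\mu)(Z,U)+\mu(Z^0,U^0)$ and use the convexity of $h$. The same construction with $a\equiv a^\circ$ and no extra drift gives $V\le C$. ∎

**Lemma 6 (growth).** In Case E, under any policy, almost surely
$$\limsup|X(t)|^2/t\le C\big(1+\limsup\Gamma(t)/t\big).$$
The same holds for $(Z,\Gamma^B)$ in $\mathsf B_\lambda$.

*Proof.* By Lemma 2(a),
$$\ell\cdot X(t+u)\ge\ell\cdot X(t)-Cu-C|N(t+u)-N(t)|.$$
Fix $y>0$. Exponential bounds and Borel–Cantelli, applied to each $N_j$, show that the last term is $o(\sqrt t)$ uniformly in $u\le y\sqrt t$. So if $\ell\cdot X(t)\ge y\sqrt t$ at a large time $t$, then $\ell\cdot X\ge y\sqrt t/3$ for a further time $y\sqrt t/C$. If this happens at arbitrarily large times, then $\limsup\Gamma(t)/t\ge y^2/C$. For $Z$, replace $N$ by $M$. ∎

## 4. The lower bound

Fix a policy with $\mathcal J(\Gamma)\le V(x)$, since other policies need no argument. We build a control for $\mathsf B_{-\lambda}$ from $x$ of cost at most $\mathcal J(\Gamma)+C\lambda$. Lemma 5, with $\mu=2\lambda/(1+2\lambda)$ and $z^0=x$, then gives $V\le V^r+C\lambda$.

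**Epochs.** Put $w(t)=g^2+\ell\cdot X(t)$, which is comparable to $g^2+|X(t)|$. Epoch $k$ begins at $t_k$, with $t_0=0$. Set
$$L=L_k=w(t_k),\qquad G=\log(rL),\qquad H=\delta LG^2.$$
Within the epoch, measure time, $T$ and $N$ from its start. End the epoch as soon as one of the following occurs:

1. its duration or its control cost reaches $L$;
2. $|w-L|\ge L/2$;
3. $|N|\ge L/(8|\ell|+1)$, or $\vartheta_j(T_j)\ge T_j+H$ for some $j$.

The $t_k$ are stopping times of the network. Each epoch contains a completion or lasts at least $\delta/C$. So the index $n(t)$ of the epoch containing $t$ has finite mean. By (2), throughout an epoch
$$|RT|+c\cdot T\le C\delta L.\tag{5}$$

**Choosing modes.** At time $i\delta$ in the epoch, let $P_i$ be $T(i\delta)$ minus $\delta$ times the sum of the modes *matched* earlier in the epoch. If a vertex $a$ of $\mathcal A_0$ satisfies $\delta a\le P_i$, use the first such vertex on $[i\delta,(i+1)\delta)$ and call it matched. Otherwise use $a^\circ$. This defines $\bar T$.

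We have $P_i\in\mathcal P$, $RP_i=RT(i\delta)$ and $c\cdot P_i=c\cdot T(i\delta)$. Also, $\|P_i\|$ is the total unmatched time so far. It grows only when no vertex fits, and then it is at most $C\delta L$ by Lemma 2(d) and (5). Therefore
$$|T-\bar T|\le C\delta L\le H.\tag{6}$$

**Constructing the noise.** In each epoch, generate the network from fresh block–segment pairs. Draw the operations in progress from their laws given the network's history. Since $t_k$ is a stopping time of the network, this preserves the network's law. Within the epoch, let $M$ have increments
$$\sum_j\big[B_j(4H+\bar T_j(t))-B_j(4H)\big].$$

At time $t$, reveal the following to the Brownian controller: the policy's seed, the earlier epochs, the operations set aside, each $B_j$ up to $4H+\bar T_j(t)$, and every block whose segment is fully revealed.

By rule 3 and (6), every other operation that the network begins by time $(i+1)\delta$ in this epoch belongs to a block whose segment ends before $3H+\bar T_j(i\delta)$. By induction on $i$, the information at time $i\delta$ therefore determines the network up to $(i+1)\delta$, or up to the end of the epoch.

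The reading positions at time $i\delta$ take finitely many values and are determined by material already revealed. Hence the unread increments of $B$ remain independent Brownian increments. It follows that $X,T,\bar T$ are adapted and that $\Pi M$ is a continuous martingale with the bracket required in (3).

**Repair.** Concatenate the epochs and put $D=b(\bar T)+M-b(T)-N$. Let $\epsilon=\delta^{1/2}g^3$. Repair $D$ with $\gamma=\lambda\kappa$ in the cone case, and with $\omega=2\epsilon g^2\le\lambda\rho$ in the bounded case. Then
$$Z=X+Y,\qquad U=rT+U^D$$
define a control for $\mathsf B_{-\lambda}$. Its extra cumulative cost is at most
$$C\int_0^t|Y|\,ds+c\cdot U^D(t).\tag{7}$$

Call an epoch *good* if rule 3 is not triggered and $D$ oscillates by less than $\epsilon L$. Since $L\ge g^2/2$, we have $\sqrt H\,G^2\le C\delta^{1/2}g^2L$. Lemma 3, (6) and the Gaussian tail bound show that each epoch is good whp. In the bounded case, a good epoch contains at most one reset.

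Put $\chi_k=0$ for a good epoch. Otherwise put
$$\chi_k=L_k(1+\text{number of resets})+\epsilon^{-1}\operatorname{osc}_k(D).$$
The right side has conditional moments polynomial in $rL_k$. By Cauchy–Schwarz,
$$E[\chi_k^p\mid\mathcal G_k]\le C_p\delta,\tag{8}$$
where $\mathcal G_k$ records the earlier epochs. On any time interval, both the oscillation of $D$ and the total size of the resets are at most $C\epsilon\sum(L_k+\chi_k)$, summed over the epochs meeting the interval.

**Summing the errors.** Let $d_k$ and $q_k$ be the duration and control cost of epoch $k$. We claim that
$$L_k\le K(d_k+q_k+\chi_k)+2(L_{k+1}-L_k).\tag{9}$$
This is immediate after an upward exit under rule 2. In every other case $L_k\le C(d_k+q_k+\chi_k)$, which suffices because $L_{k+1}\ge0$. The only case to check is a good epoch with a downward exit. There (2) and Lemma 2(a) give $L_k/2\le C(d_k+q_k)+L_k/8$.

Write $n=n(t)$ and note that $L_n\le2w(t)$. Summing (9) gives
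$$\sum_{k\le n}L_k\le K\Big(t+q(t)+\sum_{k\le n}\chi_k\Big)+6w(t),$$
where $q(t)$ is the cumulative control cost. By (8), the sum of the $\chi_k$ can be absorbed on the left. Thus
$$\sum_{k\le n}(L_k+\chi_k)\le C\big(t+q(t)+w(t)\big)\tag{10}$$
holds in expectation for every $t$. By the strong law, it also holds almost surely for large $t$. Outside Case E, it follows that (7) has $\mathcal J$-value at most $C\epsilon g^2\le\lambda$.

In Case E, let $s\le t$ lie in epoch $i$. Sum (9) from $i+1$ and use $L_i\le3L_{i+1}$ to get
$$\sum_{k=i}^nL_k\le4K\Big(t-s+\sum_{k=i}^n\chi_k\Big)+24w(t).$$
Define $\Lambda$ as in Lemma 4 with $\xi_k=8K\chi_k-1$. Then $8K\sum_{k=i}^n\chi_k\le\Lambda_{n+1}+\sum_{k=i}^nL_k$, so
$$|D(t)-D(s)|\le C\epsilon\big(t-s+w(t)+\Lambda_{n+1}\big).$$
Since $\lambda\kappa/\epsilon\to\infty$, (4) gives $|Y(t)|\le C\epsilon(w(t)+\Lambda_{n+1})$. On epoch $k$ we have $d_k\le L_k\le2w$, and hence
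$$\int_0^t\Lambda_{n(s)+1}\,ds\le\sum_{k\le n+1}\Lambda_k^2+2\int_0^tw\,ds.$$
By (10) and Lemma 6, $n(t)\le Ct$ eventually. Lemma 4 now bounds the average of (7) by $C\epsilon g^2\le\lambda$. ∎

## 5. The upper bound

Fix a Brownian control of cost at most $V(x)+1$.

### 5.1 Preparing the control

Write $dU/d\|U\|$ as a convex combination of vertices of $\mathcal A$ and delete the null vertices. This *reduction* preserves (3) and the cost, and does not increase $\|U\|$. By Lemma 2(a), all increments then satisfy
$$\|\Delta U\|\le\ell\cdot R\Delta U+Cc\cdot\Delta U.\tag{11}$$
Consequently
$$\|U(t)\|\le C\big(1+t+|Z(t)|+|M(t)|+c\cdot U(t)\big).\tag{12}$$

In the discounted cone case we also arrange, at extra cost $C\eta$, that
$$\int_0^\infty e^{-\alpha t}E\|U(t)\|^2dt\le C/\eta.\tag{13}$$
Define
$$\hat h(z)=\min\{h(y)+\alpha c\cdot p:\ y\in S,\ p\in\mathcal P,\ \Pi y=\Pi(z+Rp)\}.$$
This linear program is always feasible. Its value is Lipschitz, and it has a minimizer of size at most $C(1+|z|)$.

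Let $t^*$ be the first time that $\|U\|\ge1/\eta$. Choose $U^*$ on the segment from $U(t^*-)$ to $U(t^*)$ with $\|U^*\|=1/\eta$. Put $z^*=x+b(\bar T(t^*))+M(t^*)+RU^*$, and let $D$ be the increment of $b(\bar T)+M$ after $t^*$. For $t\ge t^*$,
$$h(Z(t))+\alpha c\cdot(U(t)-U^*)\ge\hat h(z^*)-C|D(t)|.$$

Modify the control by jumping to the minimizer for $z^*$ and thereafter only repairing $D$. For the new control, the left side is at most $\hat h(z^*)+C\sup_{s\le t}|D(s)|$. By (12), the extra cost is at most
$$CEe^{-\alpha t^*}\le C\eta\int_0^\infty e^{-\alpha t}E\|U(t)\|\,dt\le C\eta.$$
The new $\|U(t)\|$ is at most $C(\|U(t)\|\wedge\eta^{-1}+1+t+\sup_{s\le t}|M(s)|)$. This gives (13).

Now, in all cases, apply Lemma 5 with $\mu=2\lambda$ and $z^0=x^\circ$. Reduce again, and replace $Z$ by $\psi(\Pi Z)$. At total extra cost $C\lambda$, we obtain a control for $\mathsf B_\lambda$ with $a(t)\ge\lambda a^\circ$. It starts from a point $z'\in S_\lambda$ with $|z'-x|\le C\lambda$. It satisfies (11) and (12), and also (13) in the discounted cone case.

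### 5.2 Generating the control online

Put $s_i=\inf\{s\ge0:s+\sqrt\delta\|U(s)\|\ge i\delta\}$. Choose $U_i$ on the segment from $U(s_i-)$ to $U(s_i)$ so that $s_i+\sqrt\delta\|U_i\|=i\delta$. Let $z_i$ be $\psi$ of the correspondingly interpolated workload. The increments over *step* $i$ satisfy
$$\Delta s+\sqrt\delta\,\|\Delta U\|=\delta.\tag{14}$$

Group the steps into epochs. End an epoch once its total $\Delta s+\|\Delta U\|$ is at least 1; the total is then at most 2. Epoch $k$ has initial Brownian time $t_k$, initial state $Z_k$ and Brownian duration $d_k$. Let $\Theta_i$ record $s_i$ and the paths of $(\bar T,M,U)$ up to $s_i$.

On an enlarged space write $M=\Pi\sum_j\Sigma_j^{1/2}\int\sqrt{a_j}\,dW_j$, with independent standard Brownian motions $W_j$. Each $a_j$ is either identically zero or bounded below. Knight's theorem [15, Ch. V] says that orthogonal continuous martingales, run on their own bracket clocks, are independent Brownian motions. Measuring from the start of an epoch, it gives
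$$M(s)=\Pi\sum_j\tilde B_j(\bar T_j(s)),\tag{15}$$
where the $\tilde B_j$ are independent Brownian motions with covariances $\Sigma_j$, independent of the past.

Apply Knight's theorem again at $s_i$. The increments of the $\tilde B_j$ after $\bar T_j(s_i)$ are independent of everything known at $s_i$. Also $\bar T_j(s_i)\le u_j:=\bar T_j(s_{i-1})+C\delta$. Hence:

> The law of $\Theta_i$ given $\Theta_{i-1}$ and all of $\tilde B$ depends only on $\Theta_{i-1}$ and the paths $\tilde B_j|_{[0,u_j]}$.

Sampling successively from these kernels, with a fresh Brownian motion $\tilde B$ in each epoch, therefore reproduces the law of the control, including (15).

### 5.3 Steering

To *execute* $p\in\mathcal P$ means to use the allocation $p/\|p\|$ for time $\|p\|$. This moves $X$ by $rRp+b(p)$ plus noise.

**Lemma 7.** From any history with current state $x'$, and for any $y\in S_\lambda$, the network can be brought within $\eta$ of $y+ev$, for some random $e\ge0$. There is a variable $\nu\ge1$ with $E\nu^p\le C_p(1+|y-x'|)^p$ for all $p$, such that:

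- the time taken is at most $C\delta\nu$;
- $|X-y|\le C(|y-x'|+\nu)$ throughout;
- $e\le C(\operatorname{dist}(y-x',\mathcal C)+\eta\nu)$, and $e=0$ in the bounded case;
- the control cost is at most $C(|\Pi(y-x')|+\eta\nu)$.

*Proof.* Repeat the following round, and let $\nu$ count the rounds.

1. Use (A3) to reach distance $3\eta$ from $\partial S$. Abandon the round if the allotted time expires or $X$ moves by $K\eta$. For large $K$, this stage succeeds with probability at least $1/3$, by Markov's inequality for the number of completions.
2. Raise $y$ by the least nonnegative multiple of $v$ that puts $y-X$ in $\mathcal C$. Since $v\in\operatorname{int}\mathcal C$, this multiple is at most $C\operatorname{dist}(y-X,\mathcal C)$.
3. Execute $\delta p$, with $p$ from Lemma 2(c), to move a distance $\min(1,|y-X|)$ toward $y$. Abandon the round if $X$ deviates by $\eta$ from the planned motion. Stop if a planned motion ending at $y$ is completed.

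By convexity, the planned segment stays at distance at least $3\eta$ from $\partial S$. So stage 3 is feasible, and it succeeds whp by Lemma 3.

The unplanned motion in a round is at most $C\eta$, which gives the bound on $e$. Apart from raises totalling $C|y-x'|$, the distance $|y-X|$ grows by at most $C\eta$ per round. With conditional probability at least $1/4$, a round either stops the procedure or makes a planned advance of 1. This gives the moments of $\nu$.

The projected lengths of the planned moves total at most $|\Pi(y-x')|+C(e+\eta\nu)$. Stage 1 costs at most $C\eta$ per round. This gives the cost bound. ∎

### 5.4 The policy

First steer toward $Z_0=\psi(\Pi z')$. This has expected cost at most $C\lambda$. It ends within $\eta$ of $Z_0+e_0v$, where $e_0/\lambda$ has bounded moments.

Suppose that epoch $k$ starts within $\eta$ of $Z_k+e_kv$. Number its steps from 1, and measure $s,T,\bar T,U,N$ from its start. Let $X_i$ be the network state after step $i$. Take $L=1$ and $H=\delta g^9$.

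Whenever the network completes a block, sample the corresponding segment of $B_j$ from its conditional law given the block. Let $\tilde B_j$ consist of an independently simulated Brownian path of duration $4H$, followed by the increments of $B_j$.

At step $i$, generate $\Theta_i$ from $\tilde B$ as in Section 5.2, and put
$$y_i=z_i+(e_k-\lambda\kappa s_i)v,\qquad f_i=(I-\Pi)(y_i-X_{i-1}-R\Delta U).$$
Then execute
$$p_i=\Delta\bar T+\delta\Delta U+\lambda\sqrt\delta\,\|\Delta U\|a^\circ+\delta Qf_i.\tag{16}$$

*Abort* the epoch if any of the following happens:

- a required segment is not yet available;
- $Z$ oscillates by more than $\eta$ over step $i$, counting $z_{i-1}$ and $z_i$ as its endpoints;
- $|X-y_i|>10\eta$ during step $i$.

Until an abort, (16) is feasible. Indeed, by (14), its first and third terms together dominate $\lambda\delta a^\circ$. Also $|f_i|\le C\eta=o(\lambda)$. So $p_i\in\mathcal P$ by Lemma 2(b). Moreover, $y_i$ is at distance at least $\lambda\rho/2$ from $\partial S$. We record that
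$$rRp_i=R\Delta U+f_i,\qquad r\,c\cdot p_i=c\cdot\Delta U,\qquad \|p_i\|=\Delta s+(\delta+\lambda\sqrt\delta)\|\Delta U\|\le2\delta.\tag{17}$$

After an abort, sample the rest of the epoch's Brownian control from its conditional law given everything observed. Then wait two time units under any permitted allocations. In this way the generated control has the correct conditional law whether or not an abort occurs.

Finally, steer toward $y=Z_{k+1}+(e_k-\lambda\kappa d_k)^+v$. This defines $e_{k+1}$ and ends the epoch. The policy uses only completed operations and independent randomness.

**Lemma 8.** Whp the epoch is not aborted.

*Proof.* Whp the conclusions of Lemma 3 hold, $|B_j|$ and $|\tilde B_j|$ are at most $g$ on the relevant bounded intervals, and $\tilde B_j$ oscillates by at most $C\sqrt H\,g^2=o(\eta)$ over intervals of length $CH$. On this event, (14), (15) and Lemma 2(e) exclude the second cause of abort.

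We show by induction that step $i$ is completed and that $|X_i-y_i|\le2\eta$. The simulated initial path supplies the first step.

Given the claim for $i-1$, we have $|X_{i-1}-y_i|\le4\eta$. The planned move has length at most $4\eta+o(\eta)$, and the unplanned move is $o(\eta)$. So step $i$ is completed. By (2) and (17),
$$X_i-X_0=RU_i+\sum_{i'\le i}f_{i'}+b(T)+N.$$
Every term other than the sum is $O(g)$, so the sum is $O(g)$. Since $Q$ is linear, summing (16) gives
$$|T-\bar T(s_i)|\le C(\delta g+\lambda\sqrt\delta)\le H.$$

The completed blocks thus supply $B_j$ up to $\bar T_j(s_i)-2H-C\delta$. With the head start $4H$, this suffices for the next step.

By Lemma 3 and (15), $|\Pi N-M(s_i)|=o(\eta)$. Comparing (2) with (3) gives $|\Pi(X_i-y_i)|\le\eta+o(\eta)$. By the choice of $f_i$, the component $(I-\Pi)(X_i-y_i)$ contains only the unplanned motion of step $i$, which is $o(\eta)$. This closes the induction. ∎

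### 5.5 The cost

In an epoch without abort, pair $\Delta s$ units of each step's network time with its Brownian time. By (17), the steps have the same control cost in both systems. Call all other time and control cost *unpaired*. This includes steering and the whole of any aborted epoch.

Let $\mathcal G_k$ be the information used before epoch $k$. There are tame $\zeta_k\ge1$ such that:

- $|Z-Z_k|\le\zeta_k$ and $|X-Z_k-e_kv|\le\zeta_k$ throughout the epoch;
- the unpaired time is at most $\eta^2\zeta_k$;
- the unpaired control cost is at most $\lambda\zeta_k$;
- the safety stock satisfies
$$e_{k+1}\le(e_k-\lambda\kappa d_k)^++\eta\zeta_k.\tag{18}$$

Without an abort, steering starts with $|y-X|\le C\lambda$ and $\operatorname{dist}(y-X,\mathcal C)\le10\eta$. The bounds then follow from (17) and Lemma 7. With an abort, the required $\zeta_k$ has moments polynomial in $r$, so Lemma 8 and Cauchy–Schwarz preserve tameness.

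At the start of each executed step, network time is at least Brownian time. During paired time, $|X-Z|\le C(\lambda+e_k)$. Apart from the initial steering cost, therefore,
$$\Gamma(t)\le\Gamma^B(t+\delta)+C\,\mathcal E(t),\qquad \mathcal E(t)=\sum_{t_k\le t}\Big[\lambda\zeta_k^2+e_kd_k+\eta^2\zeta_k(|Z_k|+e_k)\Big].$$
The shift by $\delta$ changes $\mathcal J$ by at most $C\delta$. It remains to show that $\mathcal J(\mathcal E)\le C\lambda$. The sum has $n\le1+t+\|U(t)\|$ terms, and $\{t_k\le t\}\in\mathcal G_k$.

**Bounded case.** Here $e_k=0$ and $|Z_k|\le C$, so $\mathcal E(t)\le C\lambda\sum_{k<n}\zeta_k^2$. For discounted cost, take expectations and use (12). For average cost, use the strong law, (12) and $M(t)/t\to0$.

**Discounted cone case.** Put $\Xi=\sum_{k<n}\zeta_k$. Then $E\Xi\le CEn$ and $E\Xi^2\le CEn^2$. For $k<n$,
$$e_k\le e_0+\eta\Xi,\qquad |Z_k|\le C\Big(1+t+\|U(t)\|+\sup_{s\le t}|M(s)|\Big).$$
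Since $\sum_{k<n}d_k\le t+2$, Cauchy–Schwarz gives
$$E\mathcal E(t)\le C\lambda(1+t)\,E(1+t+\|U(t)\|)+C\eta^2E(1+t+\|U(t)\|)^2.$$
Now apply (12) and (13).

**Case E.** Let $\Delta M_k$ be the increment of $M$ over epoch $k$. It is tame and conditionally centered. By (11),
$$1\le Cd_k+\ell\cdot(Z_{k+1}-Z_k-\Delta M_k).$$
Choose a constant $K_1\ge1+E[\zeta_k\mid\mathcal G_k]$. Define $\Lambda$ as in Lemma 4 with $\xi_k=\zeta_k-K_1-K_1\ell\cdot\Delta M_k$. Put $\Phi_k=K_1\ell\cdot Z_k+\Lambda_k\ge|Z_k|$. Then
$$\zeta_k\le Kd_k+\Phi_{k+1}-\Phi_k.\tag{19}$$

Since $\lambda\kappa\ge K\eta$, induction with (18) gives $e_k\le e_0+\eta(\Phi_k+2K)$. Hence
$$\mathcal E(t)\le C(\lambda+e_0)\sum_{k<n}\zeta_k^2+C\eta\sum_{k<n}\zeta_k\Phi_k.$$
Multiplying (19) by $\Phi_k$ and summing gives
$$\sum_{k<n}\zeta_k\Phi_k\le K\sum_{k<n}d_k\Phi_k+\tfrac12\Phi_n^2\le C\int_0^{t+2}|Z|\,ds+C\sum_{k<n}(\zeta_k+\Lambda_k)+\tfrac12\Phi_n^2.$$

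Let $\bar\Gamma=\limsup\Gamma^B(t)/t$. We have $\ell\cdot Z_n\le\ell\cdot Z(t_n)$ and $t_n\le t+2$. By Lemmas 4 and 6, eventually $\Phi_n^2\le C(1+\bar\Gamma)t+Cn$. Summing (19) gives $n\le K(t+2)+\Phi_n$, so $n\le Ct$ eventually. Therefore
$$\limsup\mathcal E(t)/t\le C(\lambda+e_0)+C\eta(1+\bar\Gamma).$$
The expectation of the right side is at most $C\lambda$. This completes the upper bound. ∎

## 6. Sharpness and examples

### The exponent is sharp

Take two infinite buffers, initially empty, with $h(x)=x_1+x_2$ on $S$ and $c=0$. Arrivals are deterministic, with rates $1+1/r$ and $1-1/r$. Server $i$ serves class $i$ in deterministic unit time. Server 2 can also *help* class 1, with exponential service times $\tau_k$ of mean 1.

Assumptions (A1)–(A4) hold. The unique mode has no noise and has drift $(1,-1)$. Helping cancels this drift, so the discounted value is $V(0)=0$.

Consider the unscaled time $r^2t$, with $1\le t\le2$. Let $I$ be the total idle time, $T_*$ the helping time, and $n_*$ the number of helped jobs completed. Then
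$$r(X_1+X_2)=I+(T_*-n_*)+O(1),\qquad E(T_*-n_*)=0,\qquad rX_1\ge r-n_*-1.$$
Since queues are nonnegative at each help completion,
$$I\ge\max_{k\le n_*}\sum_{i\le k}(1-\tau_i)-O(1).$$

If $P(n_*<r/2)\ge1/2$, then $EX_1\ge1/5$. Otherwise, Donsker's theorem shows that the maximum over $k\le r/2$ exceeds $\sqrt r/C$ with probability at least $3/4$, so $EI\ge\sqrt r/C'$. In either case $Eh(X(t))\ge r^{-1/2}/C$. Integrating over $t\in[1,2]$ completes the proof of Theorem 1. ∎

This example has degenerate limiting noise. I do not know the best exponent for nondegenerate noise.

### Checking the assumptions

Let $S=\mathbb R_+^m$. Suppose that each processing activity draws on one buffer, though it may occupy several resources and feed several buffers. Processing resources may idle, and the only control costs are positive rejection penalties. Assume that:

- modes exist, and every buffer is reachable from an arrival stream;
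- the processing columns of $R$ used by modes span $\mathbb R^m$;
- each processing activity uses a resource that every mode saturates.

This includes critically loaded open multiclass networks, parallel server systems, resource sharing networks and input-queued switches.

*(A1).* Suppose that a cost-free allocation $a$ has $Ra\le0$ and $Ra\ne0$. Lower its processing levels to a minimal allocation $a'$ with $Ra'\le0$. If $(Ra')_i<0$, an activity draining buffer $i$ could be lowered further. So $a'$ is a mode. Some activity was lowered, and all its resources are unsaturated in $a'$. This is a contradiction.

*(A3).* Order the buffers so that each is fed from outside or from an earlier buffer. Idle for time $K^mu/r$, then run the feeding activities in order, for times decreasing by the factor $K$. For large $K$, the law of large numbers puts every buffer above $u$.

*(A2).* The same schedule shows that $\mathcal C$ meets $\operatorname{int}S$. The spanning condition makes $\mathcal C$ full-dimensional.

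*(A5).* Let arrivals be uncontrollable and slowed by the factor $1-1/r$, with service rates fixed. Then $-b(a)$ is the arrival-rate vector. A functional that is nonnegative on $\mathcal C$ and zero at this vector is nonnegative on every processing column. It then vanishes on the columns used by modes, so it is zero. Hence $-b(a)\in\operatorname{int}\mathcal C$.

The bounded case includes the dedicated-buffer queue of [5] with Poisson arrivals, where switching off a stream is the same as rejecting its arrivals. There (A3) holds by draining the nearly full buffers and then filling the nearly empty ones.
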